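\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\As}{\mathcal{A}}
\newcommand{\Bs}{\mathcal{B}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Np}{\mathbb{N}^{+}}
\newcommand{\Rs}{\mathcal{R}(\sigma)}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vPhi}{\boldsymbol{\Phi}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\id}{\mathsf{id}}

\begin{document}

\title{The Quantum Monad via Definite Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Abramsky, Barbosa, de Silva and Zapata proved that the homomorphism game between two finite relational structures has a perfect quantum strategy exactly when there is a Kleisli morphism between them for a graded monad of projective measurements.
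We give a short proof of this result, including the construction of the monad.
It rests on one observation: measurements are projective, commute and respect a relation if and only if the space is spanned by vectors on which they have definite values lying in that relation.
In a perfect strategy, Alice's measurement supplies such vectors for Bob.
For the monad, their tensor products reduce every verification to substitution.
\end{abstract}

\section{Introduction}

A homomorphism of relational structures assigns values to variables so that given constraints are met. Two separated players can try to persuade a verifier that such an assignment exists, one answering for a constraint and the other for a variable. If they share an entangled state, they can sometimes succeed with certainty although no assignment exists. What do they possess in its place?

The answer is a family of projective measurements, one for each variable. This was shown for graph colouring by Cameron et al.~\cite{CMNSW}, for graph homomorphisms by Man\v{c}inska and Roberson \cite{MR}, and for boolean constraint systems by Cleve and Mittal \cite{CM}. Abramsky, Barbosa, de Silva and Zapata \cite{ABSZ} treated arbitrary relational structures. They proved that perfect strategies exist exactly when \emph{quantum homomorphisms} do, and that quantum homomorphisms are the Kleisli morphisms of a graded \emph{quantum monad}. This is the result we reprove.

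The first half of the proof in \cite{ABSZ} puts a strategy into normal form. Both players are compressed by a Schmidt decomposition, and the winning conditions are vectorized into matrix equations. From these it follows that the marginal measurements are projective and commute with the square of the matrix of Schmidt coefficients, hence with that matrix itself. A theorem on joint measurability \cite{HRS} then shows that the measurements commute with one another. Culf's recent treatment of projection games \cite[Section~4]{Culf} is more compact and has the same ingredients; see also \cite{Man,DM}. The second half verifies the monad by rearranging sums of tensor products, with a case distinction on the Gaifman graph to show that the multiplication preserves relations. The extension to effect-valued measurements in \cite{AS} refers back to these calculations.

We replace both halves by applications of a single lemma. It says that the three algebraic conditions on a quantum homomorphism (projectivity, commutation, and the vanishing of forbidden products) amount together to having a spanning set of suitable joint eigenvectors. For the game, we write these vectors down. The three conditions then follow at once, with no Schmidt decomposition, functional calculus, dilation or joint measurability theorem. For the monad, we evaluate everything on these vectors. One evaluation rule for each operation yields both the preservation of relations and the monad laws.

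The ingredients have a history. The lemma is a form of simultaneous diagonalization, and the joint-eigenvalue description of operator solutions is standard; see Paddock and Slofstra \cite{PS}. The vectors we use are the states into which Alice steers Bob, in the sense of Schr\"odinger \cite{Sch}. Supports of such conditional states were used to prove projectivity in \cite{CMNSW,Man}, and are used to study perfect strategies in \cite{ZC}. Closest in spirit is the argument of Cleve, Liu and Slofstra for linear system games \cite{CLS}, which checks operator identities on the state and extends them to a subspace generated from it. That argument starts from projective measurements. Finally, our evaluation rules are those of the familiar reader monad \cite{Wad}. Our contribution is to make the spanning condition the working definition, so that it handles general measurements directly and proves both halves of the result.

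The proofs are self-contained. The three facts of linear algebra on which they rely are proved in the Appendix.

\section{From quantum homomorphisms to definite values}

Let $\sigma$ be a finite relational signature. A $\sigma$-structure $\As$ consists of a non-empty set $A$ and a relation $R^{\As} \subseteq A^k$ for each $k$-ary symbol $R$. Homomorphisms are the functions that preserve every relation, and $\Rs$ is the resulting category. Boldface letters are tuples, and functions act on tuples componentwise.

All Hilbert spaces are complex and finite-dimensional. A \emph{POVM} on $\VV$ with outcomes in a set $Y$ is a family $p = \{p(y)\}_{y \in Y}$ of positive semidefinite operators, finitely many of them non-zero, with sum $I$. It is a \emph{PVM} if each $p(y)$ is a projector, in which case $p(y)p(y') = 0$ for $y \neq y'$.

Let $\vp = (p_1, \ldots, p_k)$ be a tuple of such POVMs, and write $\vp(\vy) := p_1(y_1) \cdots p_k(y_k)$. We say that $\vp$ \emph{satisfies} a relation $S \subseteq Y^k$ if:
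\begin{itemize}
\item each $p_i$ is a PVM;
\item $[p_i(y), p_j(y')] = 0$ for all $i, j, y, y'$;
\item $\vp(\vy) = 0$ for all $\vy \notin S$.
\end{itemize}
A \emph{quantum homomorphism} from $\As$ to $\Bs$ in dimension $d \geq 1$ is a family $\{P_x\}_{x \in A}$ of PVMs on $\C^d$, with outcomes in $B$, such that $P_{\vx} := (P_{x_1}, \ldots, P_{x_k})$ satisfies $R^{\Bs}$ for every symbol $R$ and every $\vx \in R^{\As}$. These are conditions (QH1)--(QH3) of \cite{ABSZ}.

We say that a POVM $p$ has the \emph{definite value} $y$ on a non-zero vector $v$, and write
\[ p[v] = y, \qquad \mbox{if $p(y')v = 0$ for all $y' \neq y$.} \]
In this case $p(y)v = v$, so $y$ is unique. Thus $v \mapsto p[v]$ is a partial function. For a tuple we put $\vp[v] := (p_1[v], \ldots, p_k[v])$. When we write $\vp[v] \in S$, it is understood that all the components are defined.

\begin{lemma}
\label{spanlemm}
A tuple $\vp$ of POVMs on $\VV$ satisfies $S$ if and only if the vectors $v$ with $\vp[v] \in S$ span $\VV$.
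\end{lemma}
\begin{proof}
Suppose that these vectors span. On each of them, $p_i(y)$ acts as the scalar $1$ if $y = p_i[v]$, and as $0$ otherwise. Hence the operators
\[ p_i(y)^2 - p_i(y), \qquad [p_i(y), p_j(y')], \qquad \vp(\vy) \quad (\vy \notin S) \]
annihilate a spanning set, and so are zero.

Conversely, suppose that $\vp$ satisfies $S$. Then $I = \prod_i \sum_y p_i(y) = \sum_{\vy \in S} \vp(\vy)$, so the ranges of the $\vp(\vy)$, $\vy \in S$, span $\VV$. By commutation and orthogonality, $p_i(y)\vp(\vy) = 0$ for $y \neq y_i$. So $\vp[v] = \vy$ for every non-zero $v$ in the range of $\vp(\vy)$.
\end{proof}

\section{From perfect strategies to definite values}

Let $\As$ and $\Bs$ be finite. In the \emph{homomorphism game}, Alice is given a symbol $R$ and a tuple $\vx \in R^{\As}$, and answers with $\vy \in B^k$. Bob is given $x \in A$, and answers with $y \in B$. They win if $\vy \in R^{\Bs}$, and $y = y_i$ for every $i$ with $x = x_i$.

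A \emph{quantum strategy} consists of a unit vector $\psi \in \HH \otimes \KK$, a POVM $E_{R,\vx}$ on $\HH$ for each of Alice's questions, and a POVM $F_x$ on $\KK$ for each of Bob's. The answers $(\vy, y)$ occur with probability $\psi^*(E_{R,\vx}(\vy) \otimes F_x(y))\psi$. The strategy is \emph{perfect} if it never loses, that is, if for all $R$ and $\vx \in R^{\As}$:
\[ \begin{array}{lll}
\mbox{(QS1)} & \psi^*(E_{R,\vx}(\vy) \otimes F_{x_i}(y))\psi = 0 & \quad \mbox{for $y \neq y_i$,} \\[2pt]
\mbox{(QS2)} & \psi^*(E_{R,\vx}(\vy) \otimes I)\psi = 0 & \quad \mbox{for $\vy \notin R^{\Bs}$.}
\end{array} \]

We shall work in the subspace
\[ \VV := \{ (u^* \otimes I)\psi \mid u \in \HH \} \; \subseteq \; \KK , \]
which does not depend on any question. It is the row space of the coefficient matrix of $\psi$. It is therefore non-zero, and its dimension, the rank of that matrix, is the Schmidt rank of $\psi$.

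\begin{lemma}
\label{steerlemm}
In a perfect strategy, for each $R$ and $\vx \in R^{\As}$, the space $\VV$ is spanned by vectors $v$ with $F_{\vx}[v] \in R^{\Bs}$.
\end{lemma}
\begin{proof}
Write $E = E_{R,\vx}$. Each $v = (u^* \otimes I)\psi$ in $\VV$ is the sum of the vectors
\[ v_{\vy} := (u^* E(\vy) \otimes I)\psi \; \in \; \VV, \qquad \vy \in B^k . \]
If $N \geq 0$ and $\psi^*(E(\vy) \otimes N)\psi = 0$, then $(E(\vy) \otimes N)\psi = 0$ by positivity, and applying $u^* \otimes I$ gives $N v_{\vy} = 0$. Hence (QS1) shows that $F_{\vx}[v_{\vy}] = \vy$ whenever $v_{\vy} \neq 0$, and (QS2) shows that $v_{\vy} = 0$ unless $\vy \in R^{\Bs}$.
\end{proof}

We now obtain Theorems~5 and~7 of \cite{ABSZ} together.

\begin{theorem}
\label{gamethm}
Let $\As$ and $\Bs$ be finite $\sigma$-structures. The following are equivalent:
\begin{enumerate}
\item The homomorphism game from $\As$ to $\Bs$ has a perfect quantum strategy.
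\item There is a quantum homomorphism from $\As$ to $\Bs$ in some dimension $d$.
\item For some $d$, there is a perfect strategy with state $\psi = d^{-1/2} \sum_{j=1}^d e_j \otimes e_j$, in which all the measurements are projective, $E_{R,\vx}(\vy) = 0$ for $\vy \notin R^{\Bs}$, and $\sum_{\vy : y_i = y} E_{R,\vx}(\vy) = F_{x_i}(y)^T$.
\end{enumerate}
In (2) and (3), $d$ can be taken to be the Schmidt rank of the state in (1).
\end{theorem}
\begin{proof}
(1) $\Rightarrow$ (2). Suppose that $x$ occurs in a tuple of some relation of $\As$. By Lemma~\ref{steerlemm}, $\VV$ is spanned by common eigenvectors of the operators $F_x(y)$. So $F_x$ restricts to a POVM $P_x$ on $\VV$. By Lemmas~\ref{steerlemm} and~\ref{spanlemm}, $P_{\vx}$ satisfies $R^{\Bs}$ for every $\vx \in R^{\As}$; in particular these $P_x$ are PVMs. For an element $x$ that occurs in no tuple, let $P_x$ be any PVM on $\VV$ with outcomes in $B$. An orthonormal basis identifies $\VV$ with $\C^d$.

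(2) $\Rightarrow$ (3). Take the stated $\psi$, and put $F_x := P_x$ and $E_{R,\vx}(\vy) := P_{\vx}(\vy)^T$. Products of commuting projectors are projectors, and summing out factors shows that $E_{R,\vx}$ is a PVM with the stated marginals. It vanishes outside $R^{\Bs}$, which gives (QS2). For all $d \times d$ matrices $M$ and $N$,
\[ \psi^*(M^T \otimes N)\psi \; = \; \frac{1}{d} \sum_{j,l} M_{lj} N_{jl} \; = \; \frac{1}{d}\, \Tr(MN) . \]
So (QS1) follows from $P_{\vx}(\vy) P_{x_i}(y) = 0$ for $y \neq y_i$.

(3) $\Rightarrow$ (1) is trivial.
\end{proof}

\section{From definite values to the quantum monad}

Structures may now be infinite. For $d \in \Np$, let $\Q_d \As$ be the structure whose elements are the PVMs on $\C^d$ with outcomes in $A$, and in which $R^{\Q_d \As}$ is the set of tuples that satisfy $R^{\As}$. With this definition, a quantum homomorphism $\{P_x\}$ in dimension $d$ is the same thing as a homomorphism $x \mapsto P_x$ from $\As$ to $\Q_d \Bs$.

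We identify $\C^d \otimes \C^{d'}$ with $\C^{dd'}$ by the Kronecker product, which is strictly associative with unit $1 \in \C$. The operations of \cite{ABSZ} are as follows, where $f : \As \to \Bs$ is a homomorphism:
\[ \begin{array}{ll}
\eta : \As \to \Q_1 \As, & \quad \eta(x)(x') := \delta_{x,x'}, \\[4pt]
\Q_d f : \Q_d \As \to \Q_d \Bs, & \quad \Q_d f(p)(y) := \sum_{x : f(x) = y} p(x), \\[4pt]
\mu^{d,d'} : \Q_d \Q_{d'} \As \to \Q_{dd'} \As, & \quad \mu^{d,d'}(\Phi)(x) := \sum_{p} \Phi(p) \otimes p(x) .
\end{array} \]
Each formula defines a PVM, since it groups together mutually orthogonal projectors with sum $I$. In the last case these are the $\Phi(p) \otimes p(x)$, indexed by the pairs $(p,x)$.

Note that a value $\Phi[v]$ is itself a PVM, so it can be evaluated on a second vector.

\begin{lemma}
\label{ruleslemm}
Whenever the right-hand side is defined, so is the left, and
\[ \eta(x)[1] = x, \qquad \Q_d f(p)[v] = f(p[v]), \qquad \mu^{d,d'}(\Phi)[v \otimes w] = \Phi[v][w] . \]
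\end{lemma}
\begin{proof}
The first rule is the definition of $\eta$. If $y \neq f(p[v])$, every term of $\Q_d f(p)(y)$ annihilates $v$, which gives the second. If $\Phi[v] = p$, then $\mu^{d,d'}(\Phi)(x)(v \otimes w) = v \otimes p(x)w$, and this is zero unless $x = p[w]$.
\end{proof}

To combine these rules with Lemma~\ref{spanlemm}, we need only the following remark.
\begin{itemize}
\item[($*$)] If $U$ spans $\C^d$, and $W_v$ spans $\C^{d'}$ for each $v \in U$, then the vectors $v \otimes w$ with $v \in U$ and $w \in W_v$ span $\C^{dd'}$.
\end{itemize}
Indeed, their span contains $v \otimes \C^{d'}$ for every $v \in U$.

\begin{proposition}
\label{homprop}
The maps $\eta$, $\Q_d f$ and $\mu^{d,d'}$ are homomorphisms.
\end{proposition}
\begin{proof}
By Lemma~\ref{spanlemm}, it suffices in each case to find a spanning set on which the image tuple has values in the required relation.

If $\vx \in R^{\As}$, then $\eta(\vx)[1] = \vx \in R^{\As}$.

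If $\vp \in R^{\Q_d \As}$, the vectors $v$ with $\vp[v] \in R^{\As}$ span, and for these $\Q_d f(\vp)[v] = f(\vp[v]) \in R^{\Bs}$.

If $\vPhi \in R^{\Q_d \Q_{d'} \As}$, the vectors $v$ with $\vPhi[v] \in R^{\Q_{d'} \As}$ span $\C^d$. For each of them, the vectors $w$ with $\vPhi[v][w] \in R^{\As}$ span $\C^{d'}$. The products $v \otimes w$ span by ($*$), and $\mu^{d,d'}(\vPhi)[v \otimes w] = \vPhi[v][w] \in R^{\As}$.
\end{proof}

A monad \emph{graded} by the multiplicative monoid $\Np$ \cite{MPS} consists of endofunctors $T_d$ and natural transformations $\eta : \mathsf{Id} \to T_1$ and $\mu^{d,d'} : T_d T_{d'} \to T_{dd'}$, subject to two unit laws and an associative law. These laws are the last three rows of the table below. A \emph{Kleisli morphism} of grade $d$ from $\As$ to $\Bs$ is a morphism $\As \to T_d \Bs$.

\begin{theorem}
\label{monadthm}
The data $\Q_d$, $\eta$, $\mu^{d,d'}$ form an $\Np$-graded monad on $\Rs$, whose Kleisli morphisms of grade $d$ are the quantum homomorphisms in dimension $d$. For finite $\As$ and $\Bs$, there is a Kleisli morphism from $\As$ to $\Bs$ if and only if the homomorphism game has a perfect quantum strategy.
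\end{theorem}
\begin{proof}
By Proposition~\ref{homprop}, all the maps belong to $\Rs$. It remains to check functoriality, naturality and the monad laws. Let $f : \As \to \Bs$ and $g : \Bs \to \Cs$ be homomorphisms, and let $x \in A$, $p \in \Q_a \As$, $\Phi \in \Q_a \Q_b \As$ and $\Theta \in \Q_a \Q_b \Q_c \As$. By Lemma~\ref{ruleslemm}, both sides of each equation below take the indicated value on the indicated vector, whenever that value is defined.
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{r@{\;=\;}l@{\qquad}c@{\qquad}c}
\multicolumn{2}{c}{\mbox{equation}} & \mbox{vector} & \mbox{value} \\ \hline
\Q_a \id\,(p) & p & u & p[u] \\
\Q_a g(\Q_a f(p)) & \Q_a (g \circ f)(p) & u & g(f(p[u])) \\
\Q_1 f(\eta(x)) & \eta(f(x)) & 1 & f(x) \\
\Q_{ab} f(\mu^{a,b}(\Phi)) & \mu^{a,b}(\Q_a \Q_b f(\Phi)) & u \otimes v & f(\Phi[u][v]) \\
\mu^{1,a}(\eta(p)) & p & 1 \otimes u = u & p[u] \\
\mu^{a,1}(\Q_a \eta(p)) & p & u \otimes 1 = u & p[u] \\
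\mu^{ab,c}(\mu^{a,b}(\Theta)) & \mu^{a,bc}(\Q_a \mu^{b,c}(\Theta)) & u \otimes v \otimes w & \Theta[u][v][w]
\end{array} \]
For instance, in the last row the left-hand side evaluates to $\mu^{a,b}(\Theta)[u \otimes v][w]$ and the right-hand side to $\mu^{b,c}(\Theta[u])[v \otimes w]$, and each of these is $\Theta[u][v][w]$.

In every row, the vectors for which the value is defined span the space, by ($*$) and the case of Lemma~\ref{spanlemm} with $k = 1$ and $S = Y$. The value of a PVM on a vector determines how each of its projectors acts on that vector. Hence the two sides are equal.

The description of the Kleisli morphisms holds by the definition of $\Q_d \Bs$, and the last assertion is then Theorem~\ref{gamethm}.
\end{proof}

This recovers Propositions~8 and~9 and Theorem~10 of \cite{ABSZ}. The Kleisli composite of $h : \As \to \Q_d \Bs$ and $h' : \Bs \to \Q_{d'} \Cs$ is $h' \bullet h := \mu^{d,d'} \circ \Q_d h' \circ h$, and Lemma~\ref{ruleslemm} gives
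\[ (h' \bullet h)(x)[v \otimes w] \; = \; h'(h(x)[v])[w] . \]
So quantum homomorphisms compose like functions that read a parameter. They differ from such functions because the spanning set in Lemma~\ref{spanlemm} may vary from one tuple of $\As$ to another. If a single vector $v$ gave a value to every $h(x)$, then $x \mapsto h(x)[v]$ would be a classical homomorphism.

\section{Outlook}

The argument relies on probabilities being exactly zero, and on projective measurements having enough definite values. This leaves two questions:
\begin{itemize}
\item Nearly perfect strategies for projection games are close in value to tracial ones \cite{Culf}. Does an approximate form of Lemma~\ref{spanlemm} give a more elementary proof of this in finite dimensions?
\item A general POVM need not have a definite value on any vector, so our method does not cover the effect-valued monads of \cite{AS}. Is there a notion of value that does?
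\end{itemize}

\begin{thebibliography}{99}

\bibitem{ABSZ}
S.~Abramsky, R.~S. Barbosa, N.~de Silva and O.~Zapata.
The quantum monad on relational structures.
In \emph{Proc.\ MFCS}, 2017. Numbering follows arXiv:1705.07310.

\bibitem{AS}
S.~Abramsky and L.~Stinchcombe.
Effect-valued measurement models and contextuality.
arXiv:2607.25900, 2026.

\bibitem{CMNSW}
P.~J. Cameron, A.~Montanaro, M.~W. Newman, S.~Severini and A.~Winter.
On the quantum chromatic number of a graph.
\emph{Electron.\ J.\ Combin.}, 14:R81, 2007.

\bibitem{CLS}
R.~Cleve, L.~Liu and W.~Slofstra.
Perfect commuting-operator strategies for linear system games.
\emph{J.\ Math.\ Phys.}, 58:012202, 2017.

\bibitem{CM}
R.~Cleve and R.~Mittal.
Characterization of binary constraint system games.
In \emph{Proc.\ ICALP}, pages 320--331, 2014.

\bibitem{Culf}
E.~Culf.
Almost perfect strategies for projection games are approximately tracial.
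arXiv:2603.14746, 2026.

\bibitem{DM}
S.~Douglas and N.~Mghirbi.
A trace costs one quantifier: the exact complexity of perfect play in nonlocal games.
arXiv:2611.10481, 2026.

\bibitem{HRS}
T.~Heinosaari, D.~Reitzner and P.~Stano.
Notes on joint measurability of quantum observables.
\emph{Found.\ Phys.}, 38:1133--1147, 2008.

\bibitem{Man}
L.~Man\v{c}inska.
Maximally entangled states in pseudo-telepathy games.
arXiv:1506.07080, 2015.

\bibitem{MR}
L.~Man\v{c}inska and D.~E. Roberson.
Quantum homomorphisms.
\emph{J.\ Combin.\ Theory Ser.~B}, 118:228--267, 2016.

\bibitem{MPS}
S.~Milius, D.~Pattinson and L.~Schr\"oder.
Generic trace semantics and graded monads.
In \emph{Proc.\ CALCO}, 2015.

\bibitem{PS}
C.~Paddock and W.~Slofstra.
Satisfiability problems and algebras of boolean constraint system games.
arXiv:2310.07901, 2023.

\bibitem{Sch}
E.~Schr\"odinger.
Discussion of probability relations between separated systems.
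\emph{Proc.\ Cambridge Philos.\ Soc.}, 31:555--563, 1935.

\bibitem{Wad}
P.~Wadler.
Comprehending monads.
\emph{Math.\ Structures Comput.\ Sci.}, 2:461--493, 1992.

\bibitem{ZC}
E.~Zambrini Cruzeiro and A.~Cabello.
Nature's simplest perfect strategy.
arXiv:2611.36617, 2026.

\end{thebibliography}

\section*{Appendix}

\subsection*{Facts from linear algebra}

We write $M^*$ for the adjoint and $M^T$ for the transpose. An operator $M$ is positive semidefinite, $M \geq 0$, if it has the form $C^*C$. A projector is a self-adjoint idempotent. We used the following facts.
\begin{itemize}
\item If $M \geq 0$ and $v^*Mv = 0$, then $Mv = 0$. Indeed $\|Cv\|^2 = v^*Mv = 0$.
\item If $M, N \geq 0$, then $M \otimes N \geq 0$, since $C^*C \otimes D^*D = (C \otimes D)^*(C \otimes D)$.
\item The projectors of a PVM $p$ are mutually orthogonal. For $v$ in the range of $p(y)$, the non-negative numbers $v^*p(y')v$ with $y' \neq y$ sum to $v^*v - v^*p(y)v = 0$. So $p(y')v = 0$ by the first fact.
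\end{itemize}

\end{document}
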